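\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide,bm,enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\bc}{\bm{c}}
\newcommand{\bs}{\bm{s}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\col}{col}
\def\defn#1{{\sf #1}}
\setlist[enumerate]{label=\textup{(\alph*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\title{The centralizer of a Coxeter element in an Artin group}
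\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20F36; Secondary 20F55, 20F65}
\keywords{Artin groups, Coxeter element, acylindrical hyperbolicity}

\begin{document}

\begin{abstract}
We prove that the lift of a Coxeter element to an irreducible Artin group generates its own centralizer. If the Coxeter group is neither finite nor affine, then all non-trivial powers of the lift have this same centralizer, and it is hyperbolically embedded. It follows that every irreducible Artin group of infinite type is acylindrically hyperbolic.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(W,S)$ be an irreducible Coxeter system with $S=\{s_1,\dots,s_n\}$, and let $c=s_1\cdots s_n$. For finite $W$ the equality $C_W(c)=\langle c\rangle$ is classical \cite[Proposition 30]{Car}. After work of Blokhina on affine diagrams and simply-laced trees, Hollenbach and Wegener proved it for all infinite $W$ \cite[Theorem 1.1]{HW}. They asked whether it remains true for the lift $\bc=\bs_1\cdots\bs_n$ of $c$ to the Artin group $A=A(W,S)$ \cite[Question 4.3]{HW}. For finite and affine $W$ they deduced a positive answer from results of Bessis \cite{Bes} and McCammond--Sulway \cite{MS}, see \cite[Corollary 4.2]{HW}.

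We answer the question in general.

\begin{theorem}\label{thm:main}
For every irreducible Coxeter system of finite rank we have $C_A(\bc)=\langle\bc\rangle$.
\end{theorem}

Call an irreducible Coxeter system \defn{indefinite} if it is neither finite nor affine. These are the systems left open in \cite{HW}, and for them we prove more.

\begin{theorem}\label{thm:indef}
Let $(W,S)$ be an indefinite Coxeter system of finite rank. Then:
\begin{enumerate}
\item $C_W(c^k)=\langle c\rangle$ for all $k\neq0$;
\item $C_A(\bc^k)=\langle\bc\rangle$ for all $k\neq0$;
\item $\langle\bc\rangle$ is hyperbolically embedded in $A$ in the sense of \cite{DGO}.
\end{enumerate}
\end{theorem}

\noindent
None of the three statements extends to all infinite $W$ (Example \ref{ex:affine}). Part (c) settles the remaining cases of the acylindrical hyperbolicity conjecture for Artin groups, for which we refer to \cite{CMM}.

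\begin{corollary}\label{cor:AH}
The Artin group of an infinite irreducible Coxeter system of finite rank is acylindrically hyperbolic.
\end{corollary}

\noindent
The main cases known before are affine type \cite{Cal}, dimension two \cite{Vas}, and diagrams having a label $\infty$ \cite{KO}. Type $E_{10}$, for instance, belongs to none of them. The corresponding statement for finite $W$ concerns the central quotient and is proved in \cite{CW}.

Our main tool is the action of $A$ on complexes over a zigzag algebra, which goes back to Khovanov--Seidel \cite{KS} and, for arbitrary labels, to Heng--Licata \cite{HL}. The statements about $A$ rely on two theorems from recent preprints of OpenAI \cite{O1,O2}: a certain family of projective modules has trivial stabilizer in $A$, and $A$ is torsion-free. We state them as Theorems \ref{thm:detect} and \ref{thm:torsion} and do not reprove them. We also use the equality $C_W(c)=\langle c\rangle$ from \cite{HW}. The new ingredient is a two-sided estimate for the dimension of the space of morphisms between two complexes that lie far apart along the orbit of $\bc$ (Proposition \ref{prop:key}). It shows that this orbit behaves like the axis of a pseudo-Anosov mapping class. The overall strategy is modelled on Minsky's contraction theorem for Teichm\"uller geodesics \cite{Min}.

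\medskip
Section \ref{sec:cox} describes the linear dynamics of $c$. In Section \ref{sec:artin} we recall the action of $A$ on complexes and derive the estimates we need. Theorems \ref{thm:main} and \ref{thm:indef} are proved in Section \ref{sec:proof}. Section \ref{sec:outlook} contains the proof of Corollary \ref{cor:AH}, further consequences and a question.

\section{Coxeter groups}\label{sec:cox}

Unless stated otherwise, $(W,S)$ is indefinite from now on. We write $f\lesssim g$ if $f\leq Cg$ for a constant $C>0$, and $f\asymp g$ if $f\lesssim g\lesssim f$. These constants, and those in $O(1)$, depend only on $(W,S)$, the numbering of $S$ and choices fixed once and for all.

\subsection{Generalities}
The facts in this subsection can be found in \cite{Hum} and \cite[Chapter 2]{AB}. Let $m_{ij}$ be the order of $s_is_j$. Put $b_{ii}=0$ and $b_{ij}=2\cos(\pi/m_{ij})$ for $i\ne j$, so that $b_{ij}=2$ if $m_{ij}=\infty$. On $V=\RR^n$ with basis $e_1,\dots,e_n$ we consider the form $B(e_i,e_j)=2\delta_{ij}-b_{ij}$. The group $W$ acts faithfully on $V$ by $s_i(v)=v-B(e_i,v)e_i$ and preserves $B$.

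We write $v\geq0$ (resp.\ $v\gg0$) if all coordinates of $v$ are non-negative (resp.\ positive). Further, $|v|=\sum_i|v_i|e_i$ and $\|v\|=\sum_i|v_i|$. The \defn{roots} are the vectors $w(e_i)$ with $w\in W$. Each root is $\geq0$ or $\leq0$, and $s_i$ changes the sign of no root other than $\pm e_i$. We set
\[
\beta_i=s_1\cdots s_{i-1}(e_i).
\]
The standard description of the Tits cone gives the following.

\begin{lemma}\label{lem:tits}
A linear form on $V$ which vanishes on no root and is negative on only finitely many positive roots has trivial stabilizer in $W$.
\end{lemma}

Since $(W,S)$ is indefinite, $B$ is not positive semidefinite. Thus the irreducible non-negative matrix $(b_{ij})$ has Perron--Frobenius eigenvalue greater than $2$. If $\rho\gg0$ is a corresponding eigenvector, then
\begin{equation}\label{eq:rho}
-B(\rho,v)\asymp\|v\|\qquad\text{for all }v\geq0.
\end{equation}

\subsection{The spectrum of a Coxeter element}
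We need the following theorem of Ringel.

\begin{theorem}[\cite{Rin}]\label{thm:ringel}
Consider a Coxeter transformation of a connected generalized Cartan matrix which is neither of finite nor of affine type. Its spectral radius is an eigenvalue of algebraic multiplicity one, and all other eigenvalues have smaller modulus.
\end{theorem}

As the $b_{ij}$ need not be integers, we apply it to an \defn{unfolding} of $(W,S)$. This is a non-empty finite set $\widetilde S$ of vertices, each with a \defn{color} $\col(\alpha)\in\{1,\dots,n\}$ and a weight $w_\alpha>0$, together with integers $a_{\alpha\beta}=a_{\beta\alpha}\geq0$ such that
\begin{equation}\label{eq:unfold}
\sum_{\col(\beta)=j}a_{\alpha\beta}w_\beta=b_{ij}w_\alpha\qquad\text{for all $j$ and all $\alpha$ of color $i$}.
\end{equation}
In particular $a_{\alpha\beta}=0$ if $\alpha$ and $\beta$ have the same color. Unfoldings always exist, see \cite{HL} or Theorem \ref{thm:cat}(a). For quivers, eigenvectors as in the next proposition were studied by de la Pe\~na and Takane \cite{PT}.

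\begin{proposition}\label{prop:spec}
There are numbers $\lambda>\lambda_0>1$ and vectors $v^+,v^-\gg0$ with $cv^\pm=\lambda^{\pm1}v^\pm$ and $B(v^+,v^-)=-1$ such that the following holds for the linear forms $\varphi^\pm=-B(v^\mp,\,\cdot\,)$.
\begin{enumerate}
\item We have $\varphi^\pm\circ c=\lambda^{\pm1}\varphi^\pm$, and $\varphi^+(\beta_i)>0>\varphi^-(\beta_i)$ for all $i$.
\item For both $c$ and $c^{-1}$, the number $\lambda$ is a simple eigenvalue and all other eigenvalues have modulus less than $\lambda_0$. For $v\in V$ and $k\geq0$,
\[
\|c^{\pm k}v-\lambda^k\varphi^\pm(v)v^\pm\|\lesssim\lambda_0^k\|v\|.
\]
\item Every eigenvector $z\geq0$ of $c$ with positive eigenvalue is a multiple of $v^+$ or $v^-$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $N$ be the strictly upper triangular part of $(b_{ij})$. Applying $s_n,\dots,s_1$ in turn shows that $cv$ is determined by $cv+v=N(cv)+N^Tv$. For $\mu>0$ we therefore have
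\begin{equation}\label{eq:M}
cv=\mu v\iff M(\mu)v=v,\qquad\text{where } M(\mu)=\frac{\mu N+N^T}{1+\mu}.
\end{equation}
The matrix $M(\mu)$ is non-negative and irreducible. Its spectral radius exceeds $1$ at $\mu=1$, and it tends to $0$ as $\mu\to\infty$ because $N$ is nilpotent. Let $\lambda>1$ be the largest $\mu$ for which it equals $1$. Since $M(\lambda^{-1})=M(\lambda)^T$, the Perron--Frobenius theorem provides $v^\pm\gg0$ with $cv^\pm=\lambda^{\pm1}v^\pm$.

The first claim in (a) follows from the invariance of $B$. For the second, insert $v^\pm$ into the identity $v-c^{-1}v=\sum_iB(v,\beta_i)e_i$. This gives $\varphi^+(\beta_i)=(\lambda-1)v_i^-$ and $\varphi^-(\beta_i)=(\lambda^{-1}-1)v_i^+$.

For (b), let $\Delta$ be a connected component of an unfolding. It contains every color by \eqref{eq:unfold}. Order its vertices compatibly with the colors, and form $\tilde c$, $\widetilde N$ and $\widetilde M(\mu)$ from the generalized Cartan matrix $(2\delta_{\alpha\beta}-a_{\alpha\beta})_{\alpha,\beta\in\Delta}$ as above. By \eqref{eq:unfold}, the injective map $\iota\colon V\to\RR^\Delta$ with $(\iota v)_\alpha=w_\alpha v_{\col(\alpha)}$ satisfies $\widetilde N\iota=\iota N$ and $\widetilde N^T\iota=\iota N^T$. Hence $\tilde c\iota=\iota c$. Moreover, $\iota$ sends a positive eigenvector of $M(\mu)$ to a positive eigenvector of $\widetilde M(\mu)$, so these matrices have the same spectral radius. For $\mu=1$ this shows that $\Delta$ is neither of finite nor of affine type. For $\mu>\lambda$ it shows that $\mu$ is not an eigenvalue of $\tilde c$. So $\lambda$ is the largest real eigenvalue of $\tilde c$. By Theorem \ref{thm:ringel} it is simple and strictly dominant for $\tilde c$, hence also for $c$. Reversing the numbering of $S$ transposes each $M(\mu)$, so the same holds for $c^{-1}$. We choose $\lambda_0<\lambda$ close to $\lambda$.

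As $\lambda$ is simple, $\varphi^+(v^+)\neq0$ and $\lambda^{-k}c^kv\to\varphi^+(v)v^+/\varphi^+(v^+)$ for $k\to\infty$. The word $(s_1\cdots s_n)^k$ is reduced for all $k\geq 0$ \cite[Theorem 1]{Spe}, so $c^k\beta_1\geq0$. Together with (a) this yields $\varphi^+(v^+)>0$. We rescale $v^+$ so that $\varphi^+(v^+)=\varphi^-(v^-)=-B(v^+,v^-)$ equals $1$. The estimate in (b) follows.

For (c) we use an inequality of Friedland and Karlin \cite{FK}, whose short proof we include. Let $cz=\mu z$. Then $z\gg0$ by \eqref{eq:M} and irreducibility. By (b) we have $\lambda^{-1}\leq\mu\leq\lambda$, so $M(\mu)$ is a convex combination of $M=M(\lambda)$ and $M^T$. Put $u_{ij}=v_i^-M_{ij}v_j^+$ and $y_i=z_i/v_i^+$. Both the $i$-th row sum and the $i$-th column sum of $(u_{ij})$ equal $v_i^+v_i^-$. Thus
\[
\sum_iv_i^+v_i^-\frac{(Mz)_i}{z_i}=\sum_{i,j}u_{ij}\frac{y_j}{y_i}\geq\sum_{i,j}u_{ij}(1+\log y_j-\log y_i)=\sum_iv_i^+v_i^-,
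\]
with equality only if $z\in\RR v^+$. The same inequality holds for $M^T$, with equality only if $z\in\RR v^-$. Since $M(\mu)z=z$, one of the two is an equality.
\end{proof}

\subsection{Regular vectors}
We call $v\in V$ \defn{regular} if $c^kv\geq0$ for all $k\in\ZZ$. Let $\Omega$ be the set of all real multiples of regular vectors and of the roots $c^k\beta_i$ with $k\in\ZZ$, $1\le i\le n$. Then $c\,\Omega=\Omega$, and $|v|=\pm v$ for $v\in\Omega$. Observe that
\begin{equation}\label{eq:flip}
s_{i+1}\cdots s_nc^kv\in\RR e_i\quad\Longrightarrow\quad c^{k+1}v\in\RR\beta_i.
\end{equation}
If a positive root $v$ is not regular, then its sign changes at some step of the periodic sequence of reflections $\dots,s_n,\dots,s_1,s_n,\dots$, and \eqref{eq:flip} applies. So $\Omega$ contains all roots.

\begin{proposition}\label{prop:norm}
For $v\in\Omega$ we have $\|v\|\asymp|\varphi^+(v)|+|\varphi^-(v)|$. If $v$ is regular, then $\varphi^\pm(v)\geq0$.
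\end{proposition}

\begin{proof}
The second claim follows from Proposition \ref{prop:spec}(b). In the first, only $\lesssim$ needs proof. For $v=c^k\beta_i$ we have $\|v\|\lesssim\lambda^{|k|}$ and $|\varphi^\pm(v)|\asymp\lambda^{\pm k}$, which suffices.

The regular vectors form a closed cone. By compactness it is enough to show that
\[
D=\{v\text{ regular}\mid\varphi^+(v)=\varphi^-(v)=0,\ \|v\|=1\}
\]
is empty. This set is compact and convex, and $v\mapsto cv/\|cv\|$ maps it to itself. If it were non-empty, it would contain a fixed point by Brouwer's theorem. By Proposition \ref{prop:spec}(c) the fixed point would be a multiple of $v^+$ or $v^-$, contradicting $\varphi^\pm(v^\pm)=1$.
\end{proof}

\section{Artin groups}\label{sec:artin}

The \defn{Artin group} $A$ has generators $\bs_1,\dots,\bs_n$ and relations $\bs_i\bs_j\bs_i\cdots=\bs_j\bs_i\bs_j\cdots$, with $m_{ij}$ letters on each side, whenever $i\neq j$ and $m_{ij}<\infty$. Let $p\colon A\to W$ be the natural map. The \defn{exponent sum} is the homomorphism $A\to\ZZ$ sending each $\bs_i$ to $1$.

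\subsection{The action on complexes}
We use the version of the Heng--Licata action constructed in \cite[Section 2]{O2}, where we take the subset of $S$ called $X$ there to be empty. It involves a fusion category. Let $\cL$ be the finite set of its simple objects, $\mathbf1\in\cL$ the unit and $w_L>0$ the dimension of $L\in\cL$, so that $w_{\mathbf 1}=1$. The multiplicities in tensor products satisfy
\begin{equation}\label{eq:fusion}
\sum_{J\in\cL}w_J\,[L\otimes J:L']=w_Lw_{L'}.
\end{equation}
A \defn{vertex} is a pair $\alpha=(i,L)$ with $L\in\cL$ and $i\in\{1,\dots,n\}\sqcup\{f,o\}$. It has color $i$ and weight $w_\alpha=w_L$. Let $\widetilde S$ be the set of vertices with color in $\{1,\dots,n\}$.

\begin{theorem}[{\cite[Section 2]{O2}}]\label{thm:cat}
There is a finite-dimensional graded $\CC$-algebra $\Lambda=\Lambda^0\oplus\Lambda^1\oplus\Lambda^2$ with the following properties.
\begin{enumerate}
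\item $\Lambda^0$ has a basis of orthogonal idempotents $\epsilon_\alpha$ and $\Lambda^2$ has a basis of elements $t_\alpha\in\epsilon_\alpha\Lambda\epsilon_\alpha$, both indexed by the vertices. There is a symmetric trace $\tau$ with $\tau(t_\alpha)\ne0$ for which $(y,z)\mapsto\tau(yz)$ is a perfect pairing between $\Lambda_{\alpha\beta}:=\epsilon_\alpha\Lambda^1\epsilon_\beta$ and $\Lambda_{\beta\alpha}$. The numbers $a_{\alpha\beta}=\dim\Lambda_{\alpha\beta}$ make $\widetilde S$ an unfolding of $(W,S)$.
\item Put $P_\alpha=\Lambda\epsilon_\alpha$, and let $\cK$ be the homotopy category of bounded complexes of finitely generated graded projective $\Lambda$-modules. Up to isomorphism of functors, $A$ acts on $\cK$ by autoequivalences which commute with the homological and the internal shift. The generators act by the cones of the evaluation maps,
\[
\bs_iX=\Cone\Big(\bigoplus_{\col(\alpha)=i}P_\alpha\otimes_\CC\epsilon_\alpha X\longrightarrow X\Big).
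\]
\item For $J\in\cL$ there is an additive functor $F_J$ on graded projective modules which preserves the degrees of morphisms and sends $P_{(i,L)}$ to $\bigoplus_{L'}P_{(i,L')}^{\oplus[L\otimes J:L']}$. On $\cK$ it commutes with the action of $A$ up to isomorphism.
\end{enumerate}
\end{theorem}

The next two theorems are the deep inputs. The first is the equality $H(S,1)=A_X$ stated in \cite[Section 1.2]{O2}, for $X=\varnothing$. The second is a consequence of the $K(\pi,1)$ theorem.

\begin{theorem}[\cite{O2}]\label{thm:detect}
If $g\in A$ satisfies $gP_{(f,L)}\cong P_{(f,L)}$ in $\cK$ for all $L\in\cL$, then $g=1$.
\end{theorem}

\begin{theorem}[\cite{O1}]\label{thm:torsion}
The group $A$ is torsion-free.
\end{theorem}

We write a complex as $X=\bigoplus_\alpha P_\alpha\otimes X_\alpha$ with bigraded vector spaces $X_\alpha$. Since $\Hom_\Lambda(P_\alpha,P_\beta)=\epsilon_\alpha\Lambda\epsilon_\beta$, the grading of $\Lambda$ splits its differential as $\partial=\partial_0+\partial_1+\partial_2$. The complex is \defn{minimal} if $\partial_0=0$. Every complex is the direct sum of a contractible complex and a minimal one, which is unique up to isomorphism. Let $\nu_\alpha(X)$ be the dimension of $X_\alpha$ in the minimal complex, and put
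\[
x(X)=\sum_{\alpha\in\widetilde S}\nu_\alpha(X)\,w_\alpha\,e_{\col(\alpha)}\in V,\qquad\|X\|=\|x(X)\|.
\]
By Theorem \ref{thm:cat}(b), applying $\bs_i$ does not change the bigraded spaces $X_\alpha$ of a minimal complex at vertices of color different from $i$. Hence neither does $\bs_i^{-1}$. In particular, $A$ preserves the full subcategory $\cK_S$ of those $X$ with $\nu_\alpha(X)=0$ for all $\alpha\notin\widetilde S$. Every non-zero $X\in\cK_S$ satisfies $\|X\|\gtrsim1$. We fix the object
\[
G=P_{(1,\mathbf1)}\oplus\dots\oplus P_{(n,\mathbf1)}\in\cK_S.
\]

\subsection{An invariant pairing}
Let $\hom(X,Y)$ be the total dimension of the cohomology of the complex $\Hom_\Lambda(X,Y)$, summed over all homological and internal degrees. We define
\[
I(X,Y)=\sum_{J\in\cL}w_J\hom(F_JX,Y).
\]
By Theorem \ref{thm:cat} we have $I(gX,gY)=I(X,Y)$ for all $g\in A$. Part (a) of the next lemma is an analogue of Crawley-Boevey's formula for $\operatorname{Ext}^1$ over preprojective algebras \cite{CB}.

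\begin{lemma}\label{lem:pair}
Let $X\in\cK_S$ and $Y\in\cK$. Then:
\begin{enumerate}
\item $I(X,Y)\geq-B(x(X),x(Y))$;
\item $I(X,Y)\lesssim\|X\|\sum_\beta\nu_\beta(Y)$, so that $I(X,Y)\lesssim\|X\|\,\|Y\|$ if $Y\in\cK_S$;
\item $\|Y\|\lesssim I(G,Y)$ and $\|X\|\lesssim I(X,G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $X$ and $Y$ minimal and split $C=\Hom_\Lambda(X,Y)$ as $C^0\oplus C^1\oplus C^2$ according to the degree in $\Lambda$. Then
\[
\dim C^0=\dim C^2=\sum_\alpha\nu_\alpha(X)\nu_\alpha(Y),\qquad\dim C^1=\sum_{\alpha,\beta}a_{\alpha\beta}\nu_\alpha(X)\nu_\beta(Y).
\]
By minimality the differential of $C$ maps $C^1\oplus C^2$ into $C^2$. So its rank is at most $\dim C^0+\dim C^2$, and
\begin{equation}\label{eq:hom}
\sum_{\alpha,\beta}(a_{\alpha\beta}-2\delta_{\alpha\beta})\,\nu_\alpha(X)\nu_\beta(Y)\leq\hom(X,Y)\leq\dim C.
\end{equation}
The complexes $F_JX$ are minimal as well, and \eqref{eq:fusion} gives
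\[
\sum_Jw_J\,\nu_\alpha(F_JX)=w_\alpha\,x(X)_{\col(\alpha)}\qquad(\alpha\in\widetilde S).
\]
We apply \eqref{eq:hom} to each $F_JX$ and sum with the weights $w_J$. The upper bound gives (b). In the lower bound we drop the non-negative terms with $\beta\notin\widetilde S$. By \eqref{eq:unfold}, what remains is $\sum_{i,j}(b_{ij}-2\delta_{ij})x(X)_i\,x(Y)_j$. This proves (a).

Finally, $I$ is non-negative and additive in each variable, and $x(P_{(i,\mathbf1)})=e_i$. Hence
\[
I(G,Y)\gtrsim\sum_i\rho_i\,I(P_{(i,\mathbf1)},Y)\geq-B(\rho,x(Y))\gtrsim\|Y\|
\]
by (a) and \eqref{eq:rho}. The second inequality in (c) is proved in the same way.
\end{proof}

\begin{proposition}\label{prop:proper}
For each $R>0$ there are only finitely many $g\in A$ with $\|gG\|\leq R$.
\end{proposition}

\begin{proof}
Let $\|gG\|\leq R$ and $L\in\cL$, and let $Y$ be the minimal complex of $g^{-1}P_{(f,L)}$. By Theorem \ref{thm:detect} it suffices to show that $Y$ lies in a finite set of isomorphism classes. Lemma \ref{lem:pair} gives
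\[
\|Y\|\lesssim I(G,Y)=I(gG,P_{(f,L)})\lesssim R.
\]
Apart from the projective summands counted by $\|Y\|$, the complex $Y$ has exactly one, namely $P_{(f,L)}$ in bidegree $(0,0)$. So the number of summands is bounded. Their bidegrees are bounded too, because $Y$ is indecomposable and the differential only connects summands whose degrees differ by at most $2$. Thus there are finitely many possibilities for the bigraded module underlying $Y$.

Fix one of them. Its differentials form an affine variety, on which its automorphism group acts. The Zariski tangent space at $Y$ is contained in the space of $1$-cocycles of the complex of graded endomorphisms of $Y$. The tangent space to the orbit is the space of $1$-coboundaries. These agree, since
\[
\Hom_\cK(Y,Y[1])\cong\Hom_\cK(P_{(f,L)},P_{(f,L)}[1])=0.
\]
So the orbit of $Y$ is open, and a variety contains only finitely many open orbits.
\end{proof}

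\subsection{The action of the Coxeter element}
For a general $g\in A$ the vector $x(gX)$ is hard to control. For powers of $\bc$ there is an exact formula. It comes from the compatibility of the twists $\bs_i$ with the reflection functors of Bernstein, Gelfand and Ponomarev \cite{BGP}, which is familiar for preprojective algebras, see for example \cite{BK}.

\begin{proposition}\label{prop:formula}
For each $X\in\cK_S$ there are $\gamma_1,\dots,\gamma_r\in\Omega$ such that
\[
x(\bc^kX)=|c^k\gamma_1|+\dots+|c^k\gamma_r|\qquad\text{for all }k\in\ZZ.
\]
\end{proposition}

\begin{proof}
We first attach quiver representations to complexes. Choose bases of the spaces $\Lambda_{\alpha\beta}$ such that those of $\Lambda_{\alpha\beta}$ and $\Lambda_{\beta\alpha}$ are dual to each other. For a total order $\prec$ on $\{1,\dots,n\}$, let $Q_\prec$ be the quiver on $\widetilde S$ with one arrow $\alpha\to\beta$ for each basis element of $\Lambda_{\alpha\beta}$ whenever $\col(\alpha)\prec\col(\beta)$.

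Let $Y=\bigoplus_{\alpha\in\widetilde S}P_\alpha\otimes Y_\alpha$ be a complex, not necessarily minimal. Then $\partial_0$ is a differential on each $Y_\alpha$, and $\partial_1$ assigns to each arrow $\alpha\to\beta$ a linear map $Y_\alpha\to Y_\beta$. These maps anticommute with $\partial_0$. Forgetting the gradings, we obtain a representation $R_\prec(Y)$ of $Q_\prec$ on the spaces $H(Y_\alpha,\partial_0)$. An isomorphism $\psi=\psi_0+\psi_1+\psi_2$ of complexes induces an isomorphism of representations via $\psi_0$, as one sees from the terms of degree $0$ and $1$ in $\psi\partial=\partial\psi$. Moreover, $R_\prec$ is additive and vanishes on contractible complexes. So $R_\prec(Y)$ depends only on the isomorphism class of $Y$ in $\cK_S$, and its dimension vector is $(\nu_\alpha(Y))_\alpha$.

Now let $i$ be the last color for $\prec$, and let $\prec'$ be obtained by moving $i$ to the first place. The vertices of color $i$ are sinks of $Q_\prec$, and $Q_{\prec'}$ arises by reversing the arrows at these sinks. Let $X$ be minimal and let $Y=\bs_iX$ be the cone in Theorem \ref{thm:cat}(b). At vertices $\beta$ of color other than $i$ we have $Y_\beta=X_\beta$ and $\partial_0=0$, and the maps between these spaces are unchanged. For $\alpha$ of color $i$ we have, up to shifts, $Y_\alpha=X_\alpha\oplus\epsilon_\alpha X$, where $\epsilon_\alpha X=C^0\oplus C^1\oplus C^2$ with
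\[
C^0=\epsilon_\alpha\otimes X_\alpha,\qquad C^1=\bigoplus_\beta\Lambda_{\alpha\beta}\otimes X_\beta,\qquad C^2=t_\alpha\otimes X_\alpha.
\]
The evaluation map has degree $j$ on $P_\alpha\otimes C^j$, and it identifies $C^0$ with $X_\alpha$. Hence $C^1\oplus C^2$ is a subcomplex of $(Y_\alpha,\partial_0)$ with acyclic quotient. Its differential is a map $h_\alpha\colon C^1\to C^2$. By our choice of dual bases, $h_\alpha$ is a non-zero scalar multiple of the sum of the maps of $R_\prec(X)$ along the arrows ending at $\alpha$. We conclude that
\[
H(Y_\alpha,\partial_0)=\ker h_\alpha\oplus\coker h_\alpha.
\]
The map $\partial_1$ vanishes on $C^2$, and on $C^1$ it consists of the projections to the summands $X_\beta$. Therefore $R_{\prec'}(\bs_iX)$ is the direct sum of two representations: the image of $R_\prec(X)$ under the reflection functors at the sinks of color $i$, and, for each such sink $\alpha$, the sum of $\dim\coker h_\alpha$ copies of the simple representation at $\alpha$.

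For a representation $E$ put $x(E)=\sum_\alpha(\dim E_\alpha)w_\alpha e_{\col(\alpha)}$. By \cite{BGP}, the reflection functors give a bijection between the isomorphism classes of indecomposable representations of $Q_\prec$ and of $Q_{\prec'}$ which are not simple of color $i$. For such an $E$ all $h_\alpha$ are surjective and the dimension vector is reflected at the vertices of color $i$. By \eqref{eq:unfold} this replaces $x(E)$ by $s_ix(E)$. The reflection functors annihilate the simple representations of color $i$, and we extend the bijection by sending each of these to the simple representation at the same vertex. Call the result $\Sigma_i$. Then
\[
x(\Sigma_iE)=\pm s_ix(E),
\]
where the minus sign occurs only if $x(E)\in\RR e_i$. By the previous paragraph, $\Sigma_i$ takes the multiset of indecomposable summands of $R_\prec(X)$ to that of $R_{\prec'}(\bs_iX)$.

We start with the usual order and apply this for $i=n,\dots,1$, after which the order is the usual one again. So the permutation $\Sigma=\Sigma_1\cdots\Sigma_n$ takes the indecomposable summands $E_1,\dots,E_r$ of $R_<(X)$ to those of $R_<(\bc X)$. This holds for every $X\in\cK_S$, so $\Sigma^k$ takes them to those of $R_<(\bc^kX)$ for all $k\in\ZZ$. With $\gamma_j=x(E_j)$ we get $x(\Sigma^kE_j)=|c^k\gamma_j|$, which is the formula. If the minus sign never occurs along the orbit of $E_j$, then $\gamma_j$ is regular. Otherwise $\gamma_j\in\Omega$ by \eqref{eq:flip}.
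\end{proof}

For $X\in\cK_S$ we put $q^\pm(X)=\sum_j|\varphi^\pm(\gamma_j)|$. Summing the estimate of Proposition \ref{prop:spec}(b) over the $\gamma_j$ gives
\begin{equation}\label{eq:limit}
\|x(\bc^{\pm k}X)-\lambda^kq^\pm(X)v^\pm\|\lesssim\lambda_0^k\|X\|\qquad(k\geq0).
\end{equation}
In particular $q^\pm(X)$ depends only on $X$, and $q^\pm(\bc X)=\lambda^{\pm1}q^\pm(X)$. Proposition \ref{prop:norm} gives $\|X\|\asymp q^+(X)+q^-(X)$. If $X\neq0$, then $\|\bc^kX\|\gtrsim1$ for all $k\in\ZZ$, which forces both $q^+(X)$ and $q^-(X)$ to be positive. We can thus define real numbers $\eta(X)$ and $\theta(X)$ by
\[
q^\pm(X)=\lambda^{\eta(X)\pm\theta(X)}.
\]
They satisfy
\begin{equation}\label{eq:size}
\eta(\bc X)=\eta(X),\qquad\theta(\bc X)=\theta(X)+1,\qquad\|X\|\asymp\lambda^{\eta(X)+|\theta(X)|}.
\end{equation}

\begin{lemma}\label{lem:direction}
If $X\in\cK_S$ is non-zero and $\pm\theta(X)\geq0$, then
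\[
\|x(X)/q^\pm(X)-v^\pm\|\lesssim(\lambda_0/\lambda)^{|\theta(X)|}.
\]
\end{lemma}

\begin{proof}
Let $k$ be the integer part of $|\theta(X)|$ and $X_0=\bc^{\mp k}X$. Then $|\theta(X_0)|<1$, so $\|X_0\|\asymp q^\pm(X_0)=\lambda^{-k}q^\pm(X)$. Now apply \eqref{eq:limit} to $X_0$.
\end{proof}

\begin{proposition}\label{prop:key}
There is a constant $\kappa\geq1$ such that all non-zero $X,Y\in\cK_S$ with $|\theta(X)-\theta(Y)|\geq\kappa$ satisfy
\[
I(X,Y)\asymp\lambda^{\eta(X)+|\theta(X)-\theta(Y)|+\eta(Y)}.
\]
\end{proposition}

\begin{proof}
Suppose that $\theta(X)>\theta(Y)$; the other case is symmetric. Neither side changes if we apply the same power of $\bc$ to $X$ and $Y$. So we may assume that $\theta(X)\geq\kappa/2-1\geq0$ and $\theta(Y)\leq-(\kappa/2-1)$. The right-hand side is then $q^+(X)q^-(Y)$. The upper bound follows from Lemma \ref{lem:pair}(b) and \eqref{eq:size}. If $\kappa$ is large, then by Lemma \ref{lem:direction} the vectors $x(X)/q^+(X)$ and $x(Y)/q^-(Y)$ are as close as we wish to $v^+$ and $v^-$. Since $B(v^+,v^-)=-1$, Lemma \ref{lem:pair}(a) gives
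\[
I(X,Y)\geq-B(x(X),x(Y))\geq\tfrac12\,q^+(X)q^-(Y).\qedhere
\]
\end{proof}

\section{The proof}\label{sec:proof}

We begin with the Coxeter group, for which Section \ref{sec:cox} suffices.

\begin{proof}[\textbf{Proof of Theorem \ref{thm:indef}(a)}]
Let $g\in C_W(c^k)$. By Proposition \ref{prop:spec}(b), the lines $\RR v^\pm$ are eigenspaces of $c^k$, so $g$ preserves them. Thus $h=gcg^{-1}c^{-1}$ fixes $v^+$ and $v^-$. It therefore fixes $\varphi=\varphi^++t\varphi^-$ for every $t>0$. By Proposition \ref{prop:norm} no root is annihilated by both $\varphi^+$ and $\varphi^-$. As there are countably many roots, we can choose $t$ so that $\varphi$ vanishes on none of them.

The form $\varphi$ is positive on regular roots. By Proposition \ref{prop:spec}, for all large $j$ the root $c^j\beta_i$ is positive with $\varphi(c^j\beta_i)>0$, and the root $c^{-j}\beta_i$ is negative with $\varphi(c^{-j}\beta_i)<0$. Since all roots lie in $\Omega$, the form $\varphi$ is negative on only finitely many positive roots. Lemma \ref{lem:tits} gives $h=1$. Hence $g\in C_W(c)$, which equals $\langle c\rangle$ by \cite[Theorem 1.1]{HW}.
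\end{proof}

For the Artin group we turn the pairing into a metric. For $g,h,u\in A$, Lemma \ref{lem:pair} and the invariance of $I$ give
\[
I(gG,hG)\asymp\|g^{-1}hG\|\asymp\|h^{-1}gG\|\gtrsim1,\qquad I(gG,hG)\lesssim\|u^{-1}gG\|\,\|u^{-1}hG\|.
\]
So $\log_\lambda I(gG,hG)$ is bounded below, and up to bounded errors it is symmetric and satisfies the triangle inequality. We take the maximum over both orders of the arguments and add a large constant if $g\neq h$; for $g=h$ we take the value $0$. This defines a left-invariant metric $d$ on $A$ with
\[
d(g,h)=\log_\lambda I(gG,hG)+O(1)=\log_\lambda\|g^{-1}hG\|+O(1).
\]
Balls for $d$ are finite by Proposition \ref{prop:proper}. Put $\eta(g)=\eta(gG)$ and $\pi(g)=\theta(gG)-\theta(G)$. Then $\eta(\bc g)=\eta(g)$, $\pi(\bc g)=\pi(g)+1$ and $\pi(1)=0$. From \eqref{eq:size} and Proposition \ref{prop:key} we obtain
\begin{align}
d(\bc^j,g)&=\eta(g)+|\pi(g)-j|+O(1),\label{eq:E1}\\
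d(g,h)&=\eta(g)+|\pi(g)-\pi(h)|+\eta(h)+O(1)\qquad\text{if }|\pi(g)-\pi(h)|\geq\kappa.\label{eq:E2}
\end{align}
By \eqref{eq:E1}, the number $\eta(g)$ is the distance from $g$ to $\langle\bc\rangle$ up to $O(1)$, and $d(\bc^j,\bc^l)=|j-l|+O(1)$.

\begin{proof}[\textbf{Proof of Theorem \ref{thm:indef}(b)}]
Let $g\in C_A(\bc^k)$ and let $l\geq\kappa$ be a multiple of $k$. By \eqref{eq:E2},
\[
2\eta(g)+l+O(1)=d(g,\bc^lg)=d(g,g\bc^l)=d(1,\bc^l)=l+O(1).
\]
Thus $\eta(g)=O(1)$, so $C_A(\bc^k)$ lies in a bounded neighborhood of $\langle\bc\rangle$. Since balls are finite, $\langle\bc\rangle$ has finite index in $C_A(\bc^k)$. A torsion-free virtually cyclic group is cyclic, so by Theorem \ref{thm:torsion} the centralizer has a generator $z$, with $z^m=\bc$ for some $m$. We finish as in \cite[Corollary 4.1]{HW}. We have $p(z)\in C_W(c)=\langle c\rangle$, say $p(z)=c^j$. Then $c^{jm}=c$, and $m=\pm1$ because $c$ has infinite order.
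\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
The finite and affine cases are \cite[Corollary 4.2]{HW}. The indefinite case is Theorem \ref{thm:indef}(b) with $k=1$.
\end{proof}

For part (c) we verify the projection axioms of Bestvina, Bromberg and Fujiwara \cite{BBF}. Given a coset $U\in A/\langle\bc\rangle$, we join each $u\in U$ to $u\bc$ by a unit segment. This yields an oriented line $\RR_U\supseteq U$, in which we write $|a-b|$ for the distance. The group $A$ acts isometrically on the disjoint union of these lines. For $z\in A$ and $u\in U$, let $\pi_U(z)\in\RR_U$ be the point at signed distance $\pi(u^{-1}z)$ from $u$, and let $\eta_U(z)=\eta(u^{-1}z)$. Both are independent of $u$ and compatible with the action of $A$. By left invariance, \eqref{eq:E1} and \eqref{eq:E2} hold for $\pi_U$ and $\eta_U$, with $u\in U$ in place of $\bc^j$. Combining them, we find:
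\begin{equation}\label{eq:E3}
\begin{gathered}
\text{if $|\pi_U(z)-\pi_U(z')|\geq\kappa$ and $u\in U$ lies between $\pi_U(z)$ and $\pi_U(z')$,}\\
\text{then }d(z,u)+d(u,z')\leq d(z,z')+O(1).
\end{gathered}
\end{equation}
For cosets $U',U''\neq U$ put $d_U(U',U'')=\diam(\pi_U(U')\cup\pi_U(U''))$.

\begin{proposition}\label{prop:axioms}
There is a constant $\xi$ with the following properties.
\begin{enumerate}[label=\textup{(P\arabic*)},start=0]
\item If $U\neq U'$, then $\diam\pi_U(U')\leq\xi$.
\item If $U,U',U''$ are distinct, then at most one of $d_U(U',U'')$, $d_{U'}(U,U'')$ and $d_{U''}(U,U')$ exceeds $\xi$.
\item For any $U',U''$ there are only finitely many $U$ with $d_U(U',U'')>\xi$.
\end{enumerate}
\end{proposition}

\begin{proof}
(P0) Let $z,z'\in U'$ with $|\pi_U(z)-\pi_U(z')|\geq\kappa$, and let $u\in U$ lie between the two projections. By \eqref{eq:E1} for $U'$,
\[
d(z,u)+d(u,z')\geq2\eta_{U'}(u)+|z-z'|-O(1)=2\eta_{U'}(u)+d(z,z')-O(1).
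\]
Comparing with \eqref{eq:E3} shows that $\eta_{U'}(u)=O(1)$. So there is a finite set $F\subseteq A$, independent of all choices, such that $uF$ meets $U'$ for every such $u$. Suppose that there are more than $|F|$ such elements $u$. Then we find $g\in F$, $u\in U$ and $k\neq0$ with $ug\in U'$ and $u\bc^kg\in U'$. Hence $\bc^kg=g\bc^l$ for some $l$, and the exponent sum shows that $l=k$. By Theorem \ref{thm:indef}(b) we get $g\in\langle\bc\rangle$, so $U=U'$, a contradiction. Thus (P0) holds with $\xi_0=\kappa+|F|+1$ in place of $\xi$.

(P1) Let $\xi\geq 2\xi_0+\kappa$, and suppose that $d_U(U',U'')>\xi$ and $d_{U'}(U,U'')>\xi$. Fix $z\in U''$ and choose $u'\in U'$ within distance $1$ of $\pi_{U'}(z)$. By (P0) we have $|\pi_U(z)-\pi_U(u')|\geq\xi-2\xi_0$. We compute $d(z,u')$ by \eqref{eq:E1} for $U'$ and by \eqref{eq:E2} for $U$. Since $\eta_U$ is bounded below, this gives
\[
\eta_{U'}(z)\geq\eta_U(z)+\xi-O(1),
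\]
where the error does not depend on $\xi$. The same holds with $U$ and $U'$ interchanged. For large $\xi$ the two inequalities contradict each other.

(P2) Fix $z\in U'$ and $z'\in U''$. If $d_U(U',U'')>\xi$, then $|\pi_U(z)-\pi_U(z')|\geq\kappa$. By \eqref{eq:E3}, the coset $U$ meets the ball of radius $d(z,z')+O(1)$ around $z$, and this ball is finite.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:indef}(c)}]
By \cite[Theorems A and B]{BBF}, properties (P0)--(P2) yield an isometric action of $A$ on a geodesic space $\mathcal C$ which is quasi-isometric to a tree, and hence hyperbolic. The lines $\RR_U$ embed in $\mathcal C$ equivariantly, isometrically and totally geodesically. Moreover, for $U\neq U'$ the nearest point projection of $\RR_{U'}$ to $\RR_U$ has diameter at most some constant $\xi'$.

By \cite[Theorem 4.42]{DGO}, a subgroup $H$ of a group acting isometrically on a hyperbolic space is hyperbolically embedded if it acts properly, has a quasi-convex orbit and is \defn{geometrically separated}. The last condition means that for each orbit $O$ of $H$ and each $\varepsilon>0$, the intersection of $O$ with the $\varepsilon$-neighborhood of $gO$ has diameter bounded independently of $g\notin H$.

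The group $H=\langle\bc\rangle$ acts on $\RR_H$ by integer translations, which gives the first two conditions. Let $g\notin H$. If a point $a\in\RR_H$ is within $\varepsilon$ of $b\in\RR_{gH}$, then it is within $2\varepsilon$ of any point of $\RR_H$ nearest to $b$. So the set of such points $a$ has diameter at most $\xi'+4\varepsilon$. As every orbit of $H$ has finite Hausdorff distance from $\RR_H$, the third condition follows.
\end{proof}

The assumption that $(W,S)$ is indefinite cannot be dropped from Theorem \ref{thm:indef}.

\begin{example}\label{ex:affine}
Let $(W,S)$ be of type $\widetilde A_2$, so that $n=3$ and $m_{ij}=3$ for $i\neq j$. The braid relations give
\[
\bc\,\bs_2\,\bc^{-1}=\bs_1\bs_3\bs_1^{-1}=\bs_3^{-1}\bs_1\bs_3,\qquad\bc\,(\bs_3^{-1}\bs_1\bs_3)\,\bc^{-1}=\bs_1\bs_2\bs_1\bs_2^{-1}\bs_1^{-1}=\bs_2.
\]
Hence $\bs_2\in C_A(\bc^2)$ and $s_2\in C_W(c^2)$. As $c$ has infinite order, $s_2\notin\langle c\rangle$ and $\bs_2\notin\langle\bc\rangle$. So (a) and (b) fail. Part (c) fails too, because hyperbolically embedded subgroups are almost malnormal \cite{DGO}.
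\end{example}

\section{Outlook: The geometry of Artin groups}\label{sec:outlook}

By a theorem of Osin \cite[Theorem 1.2]{Osi}, a group is acylindrically hyperbolic if and only if it has an infinite proper hyperbolically embedded subgroup.

\begin{proof}[Proof of Corollary \ref{cor:AH}]
In affine type this is Calvez's theorem \cite{Cal}. In indefinite type, Osin's criterion applies to $\langle\bc\rangle$ by Theorem \ref{thm:indef}(c). This subgroup is proper because $W$ is not cyclic.
\end{proof}

For $T\subseteq S$ let $A_T$ be the subgroup generated by the $\bs_i$ with $s_i\in T$. Part (b) of the next corollary proves the weak malnormality conjecture of \cite{CMM} in indefinite type. For diagrams with a label $\infty$ the conjecture was proved in \cite{O2}.

\begin{corollary}
Let $(W,S)$ be indefinite.
\begin{enumerate}
\item The subgroup $\langle\bc\rangle$ is malnormal in $A$. If $g\in A$ satisfies $g^k=\bc^k$ for some $k\neq0$, then $g=\bc$.
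\item If $T\subsetneq S$, then $A_T\cap\bc^kA_T\bc^{-k}=\{1\}$ whenever $|k|$ is large enough.
\end{enumerate}
\end{corollary}

\begin{proof}
If $g\bc^kg^{-1}=\bc^l$ with $k\neq0$, then $k=l$ by the exponent sum, and $g\in\langle\bc\rangle$ by Theorem \ref{thm:indef}(b). This proves malnormality. A solution of $g^k=\bc^k$ centralizes $\bc^k$, so it is a power of $\bc$, and hence equal to $\bc$.

For (b) choose $s_j\notin T$. Every $g\in A_T$ satisfies $x(gG)_j=x(G)_j=1$. If $|\pi(g)|$ is large, then Lemma \ref{lem:direction} and $v^\pm\gg0$ give $\|gG\|\lesssim x(gG)_j=1$. By Proposition \ref{prop:proper} this happens for only finitely many $g$. So $\pi$ is bounded on $A_T$, and in particular $A_T\cap\langle\bc\rangle=\{1\}$. Now let $g\in A_T\cap\bc^kA_T\bc^{-k}$. Then $g\bc^k\in\bc^kA_T$, so $\pi(g)=O(1)$ and $\pi(g\bc^k)=k+O(1)$. For large $|k|$, property (P0) forces $g\langle\bc\rangle=\langle\bc\rangle$. Thus $g=1$.
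\end{proof}

The estimates of Section \ref{sec:artin} use the special form of $\bc$ through Proposition \ref{prop:formula}, and we do not know how far they extend. Recall that $w\in W$ is \defn{essential} if it lies in no proper parabolic subgroup, and \defn{straight} if $\ell(w^k)=k\,\ell(w)$ for all $k\geq1$.

\begin{question}
Let $(W,S)$ be indefinite and let $w\in W$ be straight and essential. Suppose that no non-trivial power of $w$ fixes a root, and let $\bm w\in A$ be the lift of a reduced expression of $w$. Is $C_A(\bm w)$ cyclic and hyperbolically embedded in $A$?
\end{question}

\end{document}
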